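\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\R}{\mathbb{R}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Om}{\Omega}
\newtheorem{Lemma}{Lemma}
\newtheorem{Proposition}{Proposition}
\newtheorem{Corollary}{Corollary}
\newtheorem{Theorem}{Theorem}
\newcommand{\pf}{\noindent{\bf Proof.} }
\newcommand{\eop}{\hfill$\Box$\medskip}
\newcommand{\pp}[1]{\medskip\noindent #1.\ }

\begin{document}

\title{A Universal Estimate for the Fundamental Gap on Surfaces of Non-Negative Curvature and the Renormalized Energy of Tubes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the gap between the first two Dirichlet eigenvalues of a convex domain of diameter $D$ on an arbitrary complete surface of non-negative curvature. After subtracting the ground state energy of the cross-section, we compare the domain with tubes around geodesics and determine the gap up to absolute constants. In particular, the gap is at least $c/D^2$, with one constant $c>0$ for all such surfaces. For thin domains, we obtain the optimal asymptotic constant $\pi^2$, uniformly in the metric. We also show that the Euclidean bound $3\pi^2/D^2$ fails on a positively curved surface of revolution.
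\end{abstract}

\section{Introduction}

We consider the Dirichlet eigenvalues $\lambda_1<\lambda_2\le\dots$ of a convex domain of diameter $D$ on a complete surface with Gauss curvature $K\ge0$. Our question is whether the sign of the curvature is enough to bound the {\em fundamental gap} $\Gamma=\lambda_2-\lambda_1$ from below in terms of $D$. The bound $\Gamma\ge3\pi^2/D^2$ holds in the plane \cite{AC} and on the round sphere \cite{DSW}, whereas $\Gamma D^2$ can be arbitrarily small if $K$ is negative somewhere \cite{KN}. For variable positive curvature, $\Gamma>\pi^2/D^2$ was proved in \cite{KNTW} under a condition on $\Delta\log K$, and a perturbed version of the Euclidean bound in \cite{KTW} under conditions on $\nabla K$, $\Delta K$ and $D$. These proofs rest on log-concavity of the ground state. The estimates in \cite{OSW} depend on the radius of an interior rolling ball. In their discussion of a question of Andrews \cite{An}, Khan and Tuerkoen (\cite{KT}, after Question 6.2) record as unresolved whether positivity of the curvature alone yields a gap estimate on surfaces. We prove that it does, with a constant independent of the surface.

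Our starting point is the approach of Nobis and Wittich \cite{NW} to Dirichlet problems on tubes. They subtract the ground state energy of the fibre, factor out the fibre ground state, and show that the remaining quadratic form converges to a form on the submanifold. Their error terms come from a Taylor expansion of a fixed metric, which is not available uniformly over all surfaces. We replace it by two inequalities. If $K\ge0$, the fibre ground state is a supersolution when it is evaluated at the distance to the boundary, and a subsolution when it is evaluated at the distance to a geodesic. On a surface, the fibre is an interval in both cases, so that the two renormalizations agree.

Below, we state the main result, Theorem \ref{main}, and discuss two examples. Section \ref{comp} contains the two comparisons. Granting the geometric facts collected in Proposition \ref{geo}, we use them there to identify the limit problem for thin domains. Proposition \ref{geo} is proved in Section \ref{geometry}. In Section \ref{unif}, we establish the estimates which hold without passing to a limit and finish the proof of Theorem \ref{main}.

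Throughout, $c$ and $C$ are positive absolute constants which may change from line to line. We write $|\cdot|$ for area and for the length of an interval, and $\Delta=\mathrm{div}\,\nabla$. Integrals without a measure are taken with respect to area or Lebesgue measure.

\subsection{The renormalized eigenvalues and the gap}

\noindent a. Let $M$ be a complete smooth Riemannian surface with $K\ge0$. By a {\em convex domain} we mean the interior $\Om$ of a compact subsurface of $M$ with smooth non-empty boundary, such that any two points of $\Om$ are joined by a minimizing geodesic of $M$ contained in $\Om$. We do not require this geodesic to be unique. The boundary then has non-negative geodesic curvature. By \cite{CG}, Theorem 1.10, the function $\rho:=d(\cdot,\partial\Om)$ is concave along every geodesic in $\Om$. In particular, $\Delta\rho\le0$ in the sense of distributions.

\pp{b} Let $\eps:=\max\rho$ be the inradius, attained at a point $o$. The ground state energy of the fibre $(-\eps,\eps)$ is $k_0^2$, where $k_0:=\pi/2\eps$. We define the {\em renormalized form}, the {\em renormalized eigenvalues} and the {\em effective potential} by
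$$
q^0(w):=\int_\Om|\nabla w|^2-k_0^2w^2,\qquad E_j:=\lambda_j-k_0^2,\qquad V:=\frac{\pi^2}{4\rho^2}-k_0^2 .
$$
The function $V\ge0$ is convex along geodesics in $\Om$, and $V(o)=0$. Finally, let
$$
\EE:=\inf_{x\in\Om\setminus\{o\}}\Big(V(x)+\frac1{d(o,x)^2}\Big)\ \ge\ \frac1{D^2}.
$$

\begin{Theorem}\label{main}
{\rm (i)} There are absolute constants $c,C>0$ such that every convex domain on every complete surface with $K\ge0$ satisfies
$$
c\,\EE\le\Gamma\le C\,\EE\qquad\text{and}\qquad c\,(E_1+D^{-2})\le\Gamma\le C\,(E_1+D^{-2}).
$$
In particular, $\Gamma\ge c/D^2$.

{\rm (ii)} For every $\eta>0$ there is a $\delta>0$, depending on $\eta$ only, such that $\eps\le\delta D$ implies $\Gamma\ge(\pi^2-\eta)/D^2$. The constant $\pi^2$ cannot be increased.
\end{Theorem}

\noindent{\bf Remark.} (a) For domains in the plane, the reduction to a one-dimensional operator with convex potential, and a length scale corresponding to $\EE^{-1/2}$, are due to Jerison \cite{Je}, see also \cite{GJ}. (b) Brownian motion conditioned to stay in $\Om$ forever has spectral gap $\Gamma/2$. Its relaxation time is therefore comparable to $\EE^{-1}$. (c) We do not determine the best constant in $\Gamma\ge c/D^2$ over all domains. By (ii), it is at most $\pi^2$.

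\subsection{Flat bands and a counterexample to the Euclidean bound}\label{ex}

\noindent a. By the Gauss-Bonnet theorem, $\overline\Om$ is either a disc, or it is flat with geodesic boundary. In the second case, it is the quotient of $\R\times[-\eps,\eps]$ by a translation or a glide reflection of some length $L$. Separation of variables gives $E_1=0$ and
$$
\min\{4\pi^2L^{-2},3k_0^2\}\le\Gamma\le\min\{4\pi^2L^{-2},8k_0^2\}.
$$
Moreover, $\max\{\eps,L/2\}\le D\le L/2+2\eps$ and $\EE\le\min\{4L^{-2},3k_0^2+4\eps^{-2}\}$. Hence Theorem \ref{main} holds for these bands. Bands in a flat cylinder satisfy $\Gamma D^2\to\pi^2$ as $\eps/L\to0$, which proves the last assertion of (ii). From Section \ref{comp} on, $\overline\Om$ is a disc.

\pp{b} The constant $3\pi^2$ fails even if the curvature is positive and minimizing geodesics are unique.

\begin{Theorem}\label{capsule}
There is a convex domain $\Om$ on a smooth sphere of revolution with $K>0$ such that $\partial\Om$ has positive geodesic curvature, any two points of $\overline\Om$ are joined by exactly one minimizing geodesic, and $\Gamma<3\pi^2/D^2$.
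\end{Theorem}

\pf We close a unit cylinder of length $L$ by two hemispheres. The metric is $dx^2+p(x)^2d\theta^2$, $0\le x\le L+\pi$, where $p=\sin x$ on $[0,\pi/2]$, $p=1$ on the cylinder, and $p$ is symmetric about the midpoint. The diameter is $L+\pi$. On the half $H:=\{0<\theta<\pi\}$, the modes $\sin j\theta$ with $j\ge2$ have eigenvalues at least $4$. The mode $\sin\theta$ has eigenvalues $1+\omega^2$, where $\omega^2$ runs through the spectrum of the positive form $\int(w'^2+(p^{-2}-1)w^2)\,p\,dx$ in $L^2(p\,dx)$.

Let $\beta(\omega^2)$ be the value of $w'/w$ at $\pi/2$ for the solution which is regular at the pole. This function is analytic near zero, and
$$
0<\beta(0)=\min_{w(\pi/2)=1}\int_0^{\pi/2}(w'^2+w^2\cot^2x)\sin x\,dx .
$$
For $w=(1-a\cos x)\sin x$, the integral equals $\frac23-\frac a2+\frac23a^2$. The choice $a=3/8$ gives $\beta(0)\le55/96<2/\pi$. Matching with a sine function on the cylinder, we see that the first two frequencies solve $\omega_jL+2\arctan(\omega_j/\beta(\omega_j^2))=j\pi$, $j=1,2$. Hence
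$$
\Gamma(H)=\omega_2^2-\omega_1^2=\frac{3\pi^2}{(L+2/\beta(0))^2}+O(L^{-5})<\frac{3\pi^2}{(L+\pi)^2}
$$
for large $L$. We fix such an $L$.

To smooth the metric, let $K_\delta$ be smooth and non-increasing, equal to $1$ for $x\le x_0$ and to $\delta$ for $x\ge x_0+\delta$. Solve $p_\delta''=-K_\delta p_\delta$ with $p_\delta(0)=0$, $p_\delta'(0)=1$. By the intermediate value theorem, we can choose $x_0$, tending to $\pi/2$ as $\delta\to0$, such that $p_\delta'$ vanishes at $(L+\pi)/2$. Reflection at this point gives a smooth sphere of revolution with $K>0$ and diameter $L+\pi$. Since $p_\delta/p\to1$ uniformly, the strict inequality for $\Gamma(H)$ persists for small $\delta$.

We now use the Main Theorem of \cite{ST}: if a sphere of revolution is symmetric about its equator and $K$ is non-increasing from the pole to the equator, then the cut locus of any point other than the poles lies in the opposite meridian. Thus two points of $H$ are joined by exactly one minimizing geodesic. It cannot cross $\partial H$, since reflection would produce a second one, and it cannot be tangent to the geodesic $\partial H$. So $H$ is convex, and so is $\Om:=\{x\in H:d(x,\partial H)>\tau\}$. For small $\tau$, the boundary of $\Om$ is smooth, and its geodesic curvature is positive because $K>0$. Finally, $\Gamma(\Om)\to\Gamma(H)$ as $\tau\to0$, and $D\le L+\pi$. \eop

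\section{The Comparison Problem}\label{comp}

For $\Lambda\ge0$, we write
$$
k_\Lambda:=(k_0^2+\Lambda)^{1/2},\qquad r_\Lambda:=\frac{\pi}{2k_\Lambda},\qquad Z_\Lambda:=\{V\le\Lambda\}=\{\rho\ge r_\Lambda\}.
$$

\subsection{The Distance to the Boundary}

Let $\psi_\Lambda:=\sin(k_\Lambda\min\{\rho,r_\Lambda\})$ and $\psi:=\psi_0$. The function $\psi$ is concave along geodesics. Since $|\nabla\rho|=1$ almost everywhere and $\Delta\rho\le0$, we have
\begin{equation}\label{super}
-\Delta\psi_\Lambda\ge k_\Lambda^2\,\psi_\Lambda\,1_{\Om\setminus Z_\Lambda}
\end{equation}
in the sense of distributions. Note that $Z_0$ is a null set.

\begin{Lemma}\label{outer}
{\rm (i)} For $w\in H^1_0(\Om)$, we have
$$
\int_\Om|\nabla w|^2\ge k_\Lambda^2\int_{\Om\setminus Z_\Lambda}w^2+\int_\Om\psi_\Lambda^2\,|\nabla(w/\psi_\Lambda)|^2 .
$$
In particular, $q^0(w)\ge\int\psi^2|\nabla(w/\psi)|^2$ and $E_1\ge0$.

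{\rm (ii)} If an eigenfunction $v$ with eigenvalue $\lambda_j$ has a positive maximum, then every point where it is attained lies in $Z_{E_j}$.

{\rm (iii)} Let $w$ be such an eigenfunction, or its positive or negative part. If a Lipschitz function $\chi$ vanishes on $Z_\Lambda$, then
$$
(\Lambda-E_j)\int\chi^2w^2\le\int|\nabla\chi|^2w^2 .
$$
\end{Lemma}

\pf (i) For $w\in C_c^\infty(\Om)$, test (\ref{super}) with $w^2/\psi_\Lambda$. The general case follows by approximation.

(ii) Let $\max v=1$, $\Lambda=E_j$ and $w=(v-\psi_\Lambda)_+$. This function vanishes on $Z_\Lambda$. Testing (\ref{super}) and the eigenvalue equation with $w$ gives $\int|\nabla w|^2\le k_\Lambda^2\int w^2$. By (i), $w/\psi_\Lambda$ is constant, and it vanishes at $o$. Hence $v\le\psi_\Lambda$, and $\psi_\Lambda<1$ outside $Z_\Lambda$.

(iii) Testing the equation with $\chi^2w$ gives $q^0(\chi w)=E_j\int\chi^2w^2+\int|\nabla\chi|^2w^2$. By (i), $q^0(\chi w)\ge\Lambda\int\chi^2w^2$. \eop

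The inequality $E_1\ge0$ is the classical inradius bound, cf.\ \cite{He,LY}.

\subsection{Tubes around Geodesics}

Let $r\mapsto\exp_p(rX)$, $0\le r\le1$, be a minimizing geodesic from $p$ to $q$, with parallel transport $P_r$, and put $P=P_1$. For $\xi,\zeta\in T_pM$, we vary it by exponentiating the field $\tau P_r((1-r)\xi+r\zeta)$. Since $K\ge0$, the variation formulas for the energy give
\begin{equation}\label{second}
d\big(\exp_p(\tau\xi),\exp_q(\tau P\zeta)\big)^2\le|X+\tau(\zeta-\xi)|^2+O(\tau^3).
\end{equation}
Let $\gamma:[0,T]\to M$ be a unit speed geodesic and $\sigma:=d(\cdot,\gamma)$.

\begin{Lemma}\label{inner}
For $k>0$, the function $\phi:=\cos(k\min\{\sigma,\pi/2k\})$ satisfies $-\Delta\phi\le k^2\phi$ in the sense of distributions, outside the closed balls of radius $\pi/k$ around the endpoints of $\gamma$.
\end{Lemma}

\pf Let $q$ lie in this region with $0<\sigma(q)<\pi/k$. A nearest point $p$ on $\gamma$ is not an endpoint, so $X\perp\gamma'$. We apply (\ref{second}) with $\xi=\zeta=\gamma'$, and with $\xi=0$, $\zeta=X/|X|$. This gives $\Delta\sigma\le0$ in the viscosity sense, hence in the sense of distributions. Therefore $\cos k\sigma$ is a subsolution where $\sigma<\pi/k$. There is no contribution from $\gamma$, because $\cos'(0)=0$. The positive part of a subsolution is a subsolution. \eop

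The next lemma is a pointwise version of the reduction to the core of a tube. Instead of projecting onto the fibre ground state, we take the largest multiple of it which fits below the given function.

\begin{Lemma}\label{tube}
Let $u>0$ solve $-\Delta u=\lambda u$ in a neighbourhood of $\{\sigma\le\pi/2k\}$, and let
$$
m(t):=\min_{d(q,\gamma(t))<\pi/2k}\ \log\frac{u(q)}{\cos\big(k\,d(q,\gamma(t))\big)} .
$$
If $y$ is smooth and $m-y$ has a local minimum at $t_0\in(0,T)$, then
$$
y''(t_0)+\tfrac12\,y'(t_0)^2\le k^2-\lambda .
$$
\end{Lemma}

\pf The quotient tends to infinity as the distance tends to $\pi/2k$. Hence the minimum is attained, and $m$ is lower semi-continuous. Let $q=\exp_pX$ be a minimizer for $p=\gamma(t_0)$, with $|X|=d(p,q)$. Let $e_1=\gamma'(t_0),e_2$ be an orthonormal base of $T_pM$. Put $z=\log u$ and $\Phi(Y)=-\log\cos k|Y|$, which is a smooth increasing function of $|Y|^2$. By (\ref{second}), for $\alpha\in\{0,1\}$, the function
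$$
\tau\mapsto z(\exp_q(\tau P\zeta))+\Phi\big(X+\tau(\zeta-\alpha e_1)\big)-y(t_0+\alpha\tau)
$$
has vanishing first and non-negative second derivative at zero. We denote derivatives in the frames $e_i$ and $Pe_i$ by indices. The choice $\alpha=0$ gives $z_i=-\Phi_i$ and $z_{22}\ge-\Phi_{22}$. The choice $\alpha=1$, $\zeta=e_1$ gives $z_1=y'$ and $z_{11}\ge y''$. Therefore
$$
-\lambda=\Delta z+|\nabla z|^2\ge y''-\Phi_{22}+|\nabla\Phi|^2 .
$$
If $X=0$, then $\nabla\Phi=0$, $y'=0$ and $\Phi_{22}=k^2$, and we are done. Otherwise, let $x=k|X|$ and let $\theta$ be the angle between $X$ and $e_1$. Then $y'^2=k^2\tan^2x\cos^2\theta$ and
$$
-\Phi_{22}+|\nabla\Phi|^2=-k^2+k^2\cos^2\theta\,\Big(\frac1{\cos^2x}-\frac{\tan x}{x}\Big).
$$
The last bracket is at least $(1-\cos x)/\cos^2x\ge\frac12\tan^2x$. \eop

\begin{Corollary}\label{tubecor}
{\rm (i)} If the tube $\{\sigma<r\}$ lies in $\Om$, its first Dirichlet eigenvalue is at most $\pi^2/4r^2+2\pi^2/T^2$. In particular, $E_1\le\max_\gamma V+2\pi^2/T^2$ for every geodesic $\gamma$ in $\Om$.

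{\rm (ii)} In Lemma \ref{tube}, let $\kappa>\max\{0,k^2-\lambda\}$. Then, for all $t\in[0,T]$,
$$
\log u(\gamma(t))\ge\min\{m(0),m(T)\}-\kappa T^2/8 .
$$
\end{Corollary}

\pf (i) Apply Lemma \ref{tube} to the ground state of the tube, with $k>\pi/2r$ and $y=2\log\sin(\pi t/T)$. Then $m-y$ has an interior minimum, and $y''+\frac12y'^2=-2\pi^2/T^2$. For the second statement, take $r=\min_\gamma\rho$.

(ii) For $y=\kappa(t-T/2)^2/2$, the minimum of $m-y$ must be attained at an endpoint. Moreover, $\log u(\gamma(t))\ge m(t)\ge m(t)-y(t)$. \eop

\subsection{The Limit Problem for Thin Domains}

Choose $a,b\in\overline\Om$ with $d(a,b)=D$, and let $s:=d(a,\cdot)$. This function takes the place of the tube projection. We need three facts about it and about areas. Their proof is postponed to Section \ref{geometry}.

\begin{Proposition}\label{geo}
1. For $x,y\in\overline\Om$, we have
$$
d(x,y)\le|s(x)-s(y)|+44\eps,\qquad d(a,x)+d(x,b)\le D+22\eps .
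$$

2. Let $A:=\inf\{|B(x,\eps/8)|:\rho(x)\ge\eps/2\}$. Then $|\Om\cap B(o,t)|\le CAt/\eps$ for $t\ge\eps$. If $D\ge300\eps$, then $A\ge\eps^2/512$.

3. Let $D=1$ and $0<\theta<1/2$, and let $\eps$ be small in terms of $\theta$. For $t\in[\theta,1-\theta]$, the set $\{s=t\}\cap\overline\Om$ is an arc with both endpoints on $\partial\Om$. For every interval $I\subset[\theta,1-\theta]$, the length of $\partial\Om\cap\{s\in I\}$ is at most $2(1+C_\theta\eps)|I|$, where $C_\theta$ depends on $\theta$ only.
\end{Proposition}

We will also use Lavine's theorem \cite{La}: for a continuous convex potential $W$ on a compact interval of length $L$, the first two Neumann eigenvalues of $-d^2/dt^2+W$ differ by at least $\pi^2/L^2$.

\begin{Proposition}\label{limit}
Consider a sequence of convex discs, on possibly different surfaces with $K\ge0$, such that $D=1$, $\eps\to0$ and $E_2$ stays bounded. Then $\liminf\Gamma\ge\pi^2$.
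\end{Proposition}

\pf We omit the index of the sequence and pass to subsequences freely. Thus we may assume that $\Gamma$ converges and that $E_1\to e$.

\pp{a} {\em Convergence of the forms.} Let $\nu$ be the measure on $\overline\Om$ with density $\eps^{-1}\psi^2$. By Proposition \ref{geo} (2), its total mass is bounded above. It is also bounded below. Indeed, $\rho\ge\eps/2$ on the first half of a minimizing geodesic of length $1/3$ starting at $o$, which yields $c/\eps$ disjoint balls of area at least $\eps^2/512$ on which $\psi\ge c$.

Since $K\ge0$, the square root of the Jacobian of an optimal transport is concave in time \cite{CMS}. As $\psi$ is concave, the fourth root of the Jacobian with respect to $\nu$ is concave too. Hence $(\overline\Om,d,\nu)$ satisfies the curvature-dimension condition $CD(0,4)$. By Proposition \ref{geo} (1), these spaces converge, via the maps $s$, to the unit interval in the measured Gromov-Hausdorff sense. The limit measure has full support and satisfies $CD(0,4)$, cf.\ \cite{St}. It is therefore of the form $h\,dt$, with $h^{1/3}$ concave and positive on $(0,1)$.

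We use the compactness and Mosco convergence theorems of \cite{GMS}, Section 6, in the following form. If Lipschitz functions $g$ have bounded $\int(g^2+|\nabla g|^2)d\nu$, then along a subsequence there is a $G\in H^1(h\,dt)$ with
$$
\int|g-\eta(s)|^2d\nu\to\int|G-\eta|^2h\quad(\eta\in C[0,1]),\qquad \int G'^2h\le\liminf\int|\nabla g|^2d\nu .
$$
We then write $g\to G$. If also $\tilde g\to\tilde G$, and $\eta$ is smooth, then
\begin{equation}\label{prod}
\int\eta(s)\,\tilde g\,\langle\nabla s,\nabla g\rangle\,d\nu\to\int\eta\,\tilde G\,G'\,h .
\end{equation}
To see this for $\tilde g=1$, let $\zeta'=\eta$ and apply the lower bound to $g+\tau\zeta(s)$. The terms quadratic in $\tau$ cancel, because $|\nabla s|=1$ almost everywhere, and we let $\tau\to\pm\infty$. The general case follows by approximating $\tilde G$ in $L^2(h\,dt)$ by smooth functions.

Let $u>0$ and $v$ be eigenfunctions for $\lambda_1$ and $\lambda_2$ with $\int u^2=\int v^2=\eps$. By Lemma \ref{outer} (i), $g_1:=u/\psi\to G_1\ge0$ and $g_2:=v/\psi\to G_2$. The limits are orthonormal in $L^2(h\,dt)$.

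\pp{b} {\em The potential.} Along a subsequence, the functions $t\mapsto\inf_{\{s=t\}}V$ epi-converge to some $W:[0,1]\to[0,\infty]$. This means that $\liminf V(x)\ge W(t)$ for every sequence of points with $s(x)\to t$, and that $V(x)\to W(t)$ for at least one such sequence. By Proposition \ref{geo} (1), $s$ is affine along minimizing geodesics up to an error $O(\eps)$. Since $V$ is convex, so is $W$.

Let $J=(t_-,t_+)$ be the interior of $\{W<\infty\}$. If the support of $\eta$ is disjoint from the closure of $\{W<\infty\}$, then for every fixed $\Lambda$ the function $\eta(s)$ eventually vanishes on $Z_\Lambda$. Lemma \ref{outer} (iii) with $\Lambda\to\infty$ shows that $G_1=G_2=0$ almost everywhere outside $J$. In particular, $J\ne\emptyset$.

\pp{c} {\em The density.} Fix $I=(t_1,t_2)$ with $\overline I\subset J$, and $\Lambda>\max_{\overline I}W$. Choose points with $s\to t_i$ and $V\to W(t_i)$, $i=1,2$, and join them by a minimizing geodesic $\gamma$ in $\Om$. Eventually $\rho>r_\Lambda$ on $\gamma$. Let $\phi$ be the function of Lemma \ref{inner} with $k=k_\Lambda$. Since $\rho\ge r_\Lambda-\sigma$ and $r_\Lambda/\eps\to1$, we have
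\begin{equation}\label{order}
0\le\phi\le\psi_\Lambda\le(k_\Lambda/k_0)\,\psi=(1+o(1))\,\psi .
\end{equation}
Let $I'\subset I$ be a compact interval. For $t\in I'$, the arc $\{s=t\}$ meets $\gamma$ and ends on $\partial\Om$. So $\sigma$ takes every value in $(0,r_\Lambda)$ at least twice on it. The map $(s,\sigma)$ has Jacobian at most one, and the area formula gives
$$
\int_{\{s\in I'\}}\phi^2\ge2|I'|\int_0^{r_\Lambda}\cos^2(k_\Lambda\tau)\,d\tau=r_\Lambda|I'| .
$$
On the other hand, the normal exponential map of $\partial\Om$ has Jacobian at most one up to the cut locus. Proposition \ref{geo} (3) therefore gives
$$
\int_{\{s\in I'\}}\psi^2\le(2|I'|+o(1))\int_0^\eps\sin^2(k_0\tau)\,d\tau=\eps\,(|I'|+o(1)).
$$
Together with (\ref{order}), this shows that $h=1$ on $J$ and that $\int_{\{s\in I'\}}(\psi-\phi)^2=o(\eps)$.

\pp{d} {\em The equation.} For $\zeta\in C_c^\infty(I)$, Lemma \ref{inner} gives
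$$
q^0(\zeta(s)\phi)\le\int\big(\Lambda\zeta(s)^2+\zeta'(s)^2\big)\phi^2=O(\eps).
$$
By Lemma \ref{outer} (i) and c., we obtain $\zeta(s)\phi/\psi\to\zeta$. Let $0\le\eta\in C_c^\infty(I)$. We test the equation for $u$ with $\eta(s)\phi$ and the inequality for $\phi$ with $\eta(s)u$. Subtracting, we get
$$
\int\eta'(s)\,\langle\nabla s,\phi\nabla u-u\nabla\phi\rangle\ge(E_1-\Lambda)\int\eta(s)\,u\phi .
$$
Here $\phi\nabla u-u\nabla\phi=\psi^2(g\nabla g_1-g_1\nabla g)$ with $g=\phi/\psi$. We divide by $\eps$, choose $\zeta=1$ near the support of $\eta$, and use (\ref{prod}). This yields $G_1''\le(\Lambda-e)G_1$ on $I$.

Now let $\Lambda=0$ or $0<\Lambda<\min_{\overline I}W$. Eventually, $Z_\Lambda\cap\{s\in I\}$ is a null set. From the explicit formulas, $\psi_\Lambda/\psi=1+O(\eps^2)$, with gradient $O(\eps)$. The same computation with $\psi_\Lambda$ and (\ref{super}) thus yields $G_1''\ge(\Lambda-e)G_1$ on $I$. Since $I$ is arbitrary and $W$ is continuous on $J$, we conclude that
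\begin{equation}\label{ode}
-G_1''+WG_1=eG_1,\qquad G_1>0\qquad\text{on }J .
\end{equation}

\pp{e} {\em The endpoints.} For $\Lambda=0$, the last computation is valid for every smooth $\eta\ge0$ on $[0,1]$, because (\ref{super}) holds on all of $\Om$. Hence
$$
\int_J\eta'G_1'\le e\int_J\eta\,G_1 ,
$$
and this extends to Lipschitz functions $\eta\ge0$. By (\ref{ode}), $G_1'(t)+e\int_{t_-}^tG_1$ is non-decreasing, so $G_1'$ has a limit in $[-\infty,\infty)$ at $t_-$. The choice $\eta=(1-(t-t_-)/\tau)_+$ with $\tau\to0$ shows that this limit is non-negative. In the same way, $G_1'(t_+)$ is finite and non-positive. In particular, $WG_1$ is integrable on $J$.

\pp{f} {\em The gap.} We exhaust $J$ by intervals $J'=[t_-',t_+']$ as follows. If $G_1(t_-)>0$, then $W$ is integrable near $t_-$, and we take $t_-'=t_-$. Otherwise we take points $t_-'\downarrow t_-$ at which $G_1'>0$. The other endpoint is treated symmetrically. On $J'$, the positive function $G_1$ is the Neumann ground state for the potential given by the finite measure
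$$
W\,dt+\kappa_-\delta_{t_-'}+\kappa_+\delta_{t_+'},\qquad \kappa_\pm:=\mp\,G_1'(t_\pm')/G_1(t_\pm')\ge0 .
$$
This measure is a weak limit of continuous convex potentials: replace $W$ by tangent lines near the endpoints, $\delta_{t_-'}$ by $2n^2(t_-'+1/n-t)_+$, and $\delta_{t_+'}$ by its mirror image. The eigenvalues converge, since $H^1(J')$ embeds compactly into $C(J')$. By Lavine's theorem, the gap on $J'$ is at least $\pi^2$. For $F:=G_2/G_1$, this gives
$$
\int_{J'}G_1^2F'^2\ge\pi^2\min_{\alpha\in\R}\int_{J'}(G_2-\alpha G_1)^2 .
$$
Letting $J'$ increase to $J$, we obtain $\int_JG_1^2F'^2\ge\pi^2$. Finally, for $\eta\in C_c^\infty(J)$,
$$
\Gamma=\int g_1^2\,|\nabla(g_2/g_1)|^2d\nu\ge\int\Big(2\eta(s)\langle\nabla s,g_1\nabla g_2-g_2\nabla g_1\rangle-\eta(s)^2g_1^2\Big)d\nu .
$$
By (\ref{prod}), the right hand side tends to $\int_J(2\eta F'-\eta^2)G_1^2$. The supremum over $\eta$ is $\int_JG_1^2F'^2$. \eop

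\section{The Geometry of Convex Discs and a Proof of Proposition \ref{geo}}\label{geometry}

We use Toponogov's theorem in the following form. If two minimizing geodesics of lengths $P,Q$ start at one point with angle $\alpha$, the distance of their endpoints is at most $(P^2+Q^2-2PQ\cos\alpha)^{1/2}$. In the first two subsections, we scale so that $\eps=1$.

\subsection{The distance from a diameter}

The covering argument used here is familiar from estimates of the Urysohn width, cf.\ \cite{Gr}, Appendix 1. Let $\gamma_0\subset\overline\Om$ be a minimizing geodesic from $a$ to $b$. We claim that
\begin{equation}\label{near}
d(x,\gamma_0)\le11\qquad\text{for all }x\in\overline\Om .
\end{equation}
Part (1) then follows from the triangle inequality.

Let $x\notin\gamma_0$, and join $x$ to $a$ and $b$ by minimizing geodesics in $\overline\Om$. Two minimizing geodesics with a common starting point and different endpoints can meet again only if one contains the other. This is excluded here by $x\notin\gamma_0$ and $d(a,b)=D$. Hence the triangle is a Jordan curve and bounds a closed disc in $\overline\Om$. A shortest path from a point of this disc to $\partial\Om$ meets the triangle. So the disc is covered by the closed $1$-neighbourhoods of the three sides. By Sperner's lemma, they have a common point $z$.

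Let $P_a,P_b,P_x$ be the distances from $z$ to the vertices. The sum of any two of them exceeds the corresponding side by at most $2$. If $z$ is not a vertex, two of the three directions from $z$ to the vertices make an angle of at most $2\pi/3$. If $P,Q$ are their lengths, then
$$
P+Q-2\le(P^2+Q^2+PQ)^{1/2}\le P+Q-\tfrac14\min\{P,Q\}.
$$
In every case, one of $P_a,P_b,P_x$ is at most $8$. If $P_a\le8$, then
$$
P_x+P_b-2\le d(x,b)\le D\le P_a+P_b
$$
gives $P_x\le10$. The case $P_b\le8$ is symmetric. Thus $P_x\le10$ always holds, and (\ref{near}) follows.

\subsection{Area estimates}

Let $D\ge300$ and $\rho(x)\ge1/2$. Choose $y\in\Om$ with $d(x,y)\ge D/3$, and let
$$
\rho(x)-\tfrac1{16}<\tau<\rho(x)-\tfrac1{32}.
$$
By concavity, the set $\{\rho\ge\tau\}$ is connected and contains the first $1/32$ of a minimizing geodesic in $\Om$ from $x$ to $y$. Each of its points is within distance $1$ of $S_\tau:=\{\rho=\tau\}$. Hence $S_\tau$ has diameter at least $D/96-2\ge1$.

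The set $\{\rho\le\tau\}\subset\overline\Om$ is connected, because $\partial\Om$ is. A disc is unicoherent: two closed connected sets which cover it have a connected intersection. Therefore $S_\tau$ is connected. It meets $B(x,1/16)$ and leaves $B(x,1/8)$, so its length inside $B(x,1/8)$ is at least $1/16$. The coarea formula gives $A\ge1/512$.

By (\ref{near}), for $t\ge1$, the set $\Om\cap B(o,t)$ is covered by at most $Ct$ balls of radius $12$. Each has area at most $144\pi$. This proves (2) for $D\ge300$. For $D<300$, the Bishop-Gromov inequality gives $|\Om|\le|B(x,300)|\le C|B(x,1/8)|$ for every $x\in\Om$, and (2) follows again.

\subsection{The cross-sections}

For (3), we use the critical point theory of distance functions \cite{GS}. Let $D=1$ and $U:=\{\theta/2\le s\le1-\theta/2\}\cap\overline\Om$. At $x\in U$, let $\alpha$ be the angle between any minimizing geodesic to $a$ and any minimizing geodesic to $b$. Their lengths $P,Q$ are at least $\theta/2$. By (1) and Toponogov's theorem,
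$$
2PQ(1+\cos\alpha)\le(P+Q)^2-1\le(1+22\eps)^2-1 .
$$
Thus $\alpha\ge\pi-C_\theta\sqrt\eps$. If $x\in\partial\Om$, both geodesics can be chosen in $\overline\Om$. Their directions then lie in one closed half-plane, so both are within $C_\theta\sqrt\eps$ of the tangent line of $\partial\Om$.

Hence, after enlarging $C_\theta$, every $x\in U$ has a unit vector which makes an angle larger than $\pi-C_\theta\sqrt\eps$ with all minimizing geodesics to $a$, and which is tangent to $\partial\Om$ if $x\in\partial\Om$. The angle condition is open. A partition of unity gives a smooth vector field $X$ near $U$, tangent to $\partial\Om$, with $|X|\le1$. By the first variation formula, $s$ increases along its flow at a rate of at least $1-C_\theta\eps$.

The flow identifies $U$ with the product of an interval and the level set $S=\{s=t\}\cap\overline\Om$, and $S$ is a compact topological one-manifold with boundary $S\cap\partial\Om$. For $t\in[\theta,1-\theta]$, any two points of $S$ are joined by a geodesic of length at most $44\eps$, which stays in $U$. So $S$ is connected. It meets $\partial\Om$, since $\partial\Om$ is connected and comes within $\eps$ of both $a$ and $b$. Thus $S$ is an arc, and $\partial\Om\cap U$ consists of exactly two flow lines. The lower bound for the rate of increase of $s$ gives the length estimate. This completes the proof of Proposition \ref{geo}. \eop

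\section{Uniform Estimates}\label{unif}

We again scale so that $\eps=1$. Then $D\ge1$. We denote by $u>0$ the ground state of $\Om$.

\subsection{Local estimates}

The following standard consequences of $K\ge0$ hold with absolute constants, for balls $B=B(x,r)\subset\Om$ and $0\le\lambda\le8$.
\begin{itemize}
\item[(L1)] The first Dirichlet eigenvalue of $B$ is at most that of the Euclidean disc of radius $r$, hence less than $6/r^2$ \cite{Ch}.
\item[(L2)] If $w>0$ and $-\Delta w=\lambda w$ on $B$, then $|\nabla\log w|(x)\le C/r$ \cite{CY}.
\item[(L3)] If $w\ge0$ is Lipschitz and $-\Delta w\le\lambda w$ on $B$, then $w(x)^2\le C|B|^{-1}\int_Bw^2$ \cite{LS}.
\item[(L4)] If $f_B$ is the mean of $f$ over $B$, then $\int_B(f-f_B)^2\le Cr^2\int_B|\nabla f|^2$ \cite{Bu}.
\end{itemize}
For (L2) and (L3), one applies the results on harmonic and subharmonic functions to $e^{\sqrt\lambda\,t}w$ on $M\times\R$.

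\subsection{The lower bound}

\begin{Proposition}\label{lower}
We have $\Gamma\ge c\max\{E_2,D^{-2}\}$.
\end{Proposition}

\pf Let $\ell:=\min\{D,E_2^{-1/2}\}$. We may assume that $\Gamma\le\ell^{-2}/8$. By (L1), $\lambda_1<6$. If $\ell<D$, then $\frac78E_2\le E_1<6$. Whether or not $\ell<D$, we therefore have $\ell>1/3$, $\Gamma<1$ and $\lambda_2<7$.

Let $w_+$ and $w_-$ be the positive and the negative part of a second eigenfunction, each rescaled to have maximum one, attained at $p_+$ and $p_-$. We choose the sign so that $u(p_-)\le u(p_+)$. By Lemma \ref{outer} (ii), $p_\pm\in Z_{E_2}$. Let $\gamma:[0,T]\to\Om$ be a minimizing geodesic from $p_-$ to $p_+$. By concavity,
\begin{equation}\label{wide}
\rho\ge\frac{\pi}{2\sqrt{\lambda_2}}>\frac12\qquad\text{on }\gamma .
\end{equation}

\pp{a} {\em Localization.} We claim that
\begin{equation}\label{mass}
T\le60\ell,\qquad\int w_-^2\le CA\ell .
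\end{equation}
For $\ell=D$, this follows from Proposition \ref{geo} (2). Let $\ell^{-2}=E_2$ and $Z:=Z_{2E_2}$. For $z\in Z\setminus\{o\}$, we have $V\le E_2/2$ on the first quarter of a minimizing geodesic in $\Om$ from $o$ to $z$. Corollary \ref{tubecor} (i) gives
$$
\tfrac78E_2\le E_1\le\tfrac12E_2+\frac{32\pi^2}{d(o,z)^2}.
$$
Hence $Z\subset B(o,30\ell)$, and $T\le60\ell$. Lemma \ref{outer} (iii) with $\chi=\min\{1,d(\cdot,Z)/\ell\}$ gives $\int\chi^2w_-^2\le\int_{\{\chi<1\}}w_-^2$. Thus $\int w_-^2\le2|\Om\cap B(o,31\ell)|$, and (\ref{mass}) follows from Proposition \ref{geo} (2).

\pp{b} {\em The ground state along $\gamma$.} Let $k^2:=\lambda_2+\Gamma<8$ and $r:=\pi/2k$. Then $1/2<r<\min_\gamma\rho$ by (\ref{wide}). Let $p$ be one of the points $p_\pm$, and $d:=d(p,\cdot)$. By (L2), $u\ge c\,u(p)$ where $d\le1/4$. On $\{1/4<d<r\}$, the function $u$ is superharmonic, while $\log(r/d)$ is subharmonic because $\Delta d\le1/d$. The maximum principle gives, on this set,
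$$
u\ge c\,u(p)\log(r/d)\ge c\,u(p)\,(1-d/r)\ge c\,u(p)\cos kd .
$$
So the function $m$ of Lemma \ref{tube} satisfies $m(0),m(T)\ge\log u(p_-)-C$. We have $k^2-\lambda_1=2\Gamma$, and $\Gamma T^2\le C$ by (\ref{mass}). Corollary \ref{tubecor} (ii) with $\kappa=3\Gamma$, followed by (L2), yields
\begin{equation}\label{noneck}
u\ge c\,u(p_-)\qquad\text{on }\{d(\cdot,\gamma)<1/4\}.
\end{equation}

\pp{c} {\em A chain of balls.} Let $n=\lceil8T\rceil$, and let $x_0=p_-,\dots,x_n=p_+$ be equally spaced points on $\gamma$. Put $f:=w_-/u$ and $B_j:=B(x_j,1/8)$, so that $|B_j|\ge A$. Let $f_j$ be the mean of $f$ over $B_j$, and $I_j:=\int_{B(x_j,1/4)}|\nabla f|^2$. By (L4) on $B(x_j,1/4)\supset B_j\cup B_{j+1}$,
$$
|f_j-f_{j+1}|\le C(I_j/A)^{1/2}.
$$
By (L3), the mean of $w_-\ge w_-^2$ over $B_0$ is at least $c$. With (L2), this gives $f_0\ge c/u(p_-)$. Also by (L3), $w_+>0$ on a subset of $B_n$ of area at least $cA$. There $f=0$, so (L4) gives $f_n\le C(I_n/A)^{1/2}$. Summing up and using $n+1\le C\ell$, we obtain
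$$
\frac{c}{u(p_-)^2}\le f_0^2\le\frac{C\ell}{A}\sum_{j=0}^nI_j .
$$
The balls $B(x_j,1/4)$ have bounded overlap, since $\gamma$ is minimizing. Hence (\ref{noneck}) implies
$$
\frac{cA}{\ell}\le\int u^2|\nabla f|^2=\int|\nabla w_-|^2-\lambda_1w_-^2=\Gamma\int w_-^2 .
$$
By (\ref{mass}), $\Gamma\ge c\,\ell^{-2}$. \eop

\subsection{The upper bound}

\begin{Proposition}\label{upper}
Both $\EE$ and $E_2$ are at most $C(E_1+D^{-2})$.
\end{Proposition}

\pf Let $\Lambda:=400^2(E_1+D^{-2})$ and $t:=\Lambda^{-1/2}$.

\pp{a} We claim that $Z_\Lambda$ is not contained in $B(o,t)$. Suppose that it is. Lemma \ref{outer} (iii) with $\chi=\min\{1,d(\cdot,B(o,t))/t\}$ then gives
\begin{equation}\label{conc}
\int_\Om u^2\le3\int_{\Om\cap B(o,2t)}u^2 .
\end{equation}
Choose $p\in\Om$ with $d_0:=d(p,o)\ge D/3$, and let $d:=d(p,\cdot)$. Since $\psi\ge0$ is concave, $\langle\nabla\psi,\nabla d\rangle\le\psi/d$ almost everywhere. Together with $\Delta d\le1/d$, this gives $\mathrm{div}(\psi^2\nabla d)\le3\psi^2/d$.

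Let $\zeta$ be the piecewise linear tent function with support $[d_0/2,d_0+2t]$ and with peak value $4t$ at $d_0-2t$. We test the last inequality with $\zeta(d)g^2$, where $g=u/\psi$. There is no boundary term, because $g$ is Lipschitz and $\psi$ vanishes on $\partial\Om$. We obtain
$$
-\int\zeta'(d)\,u^2\le3\int\frac{\zeta(d)}{d}\,u^2+2\int\zeta(d)\,\psi^2g\,|\nabla g| .
$$
Here $\zeta'(d)=-1$ on $B(o,2t)$, while $\zeta'\le48t/D$ and $3\zeta(d)/d\le72t/D$ everywhere. By Lemma \ref{outer} (i), $\int\psi^2|\nabla g|^2\le E_1\int u^2$. Therefore
$$
\int_{\Om\cap B(o,2t)}u^2\le\Big(\frac{120\,t}{D}+8t\sqrt{E_1}\Big)\int_\Om u^2\le\frac{128}{400}\int_\Om u^2,
$$
which contradicts (\ref{conc}).

\pp{b} By a., there is a minimizing geodesic of length $t$ in $\Om$, starting at $o$, on which $V\le\Lambda$. Its endpoint shows that $\EE\le2\Lambda$. If $t\ge6$, the open tubes of radius $r_\Lambda\le1$ around its first and its last third are disjoint subsets of $\Om$. By Corollary \ref{tubecor} (i) and the min-max principle, $E_2\le\Lambda+18\pi^2/t^2=C\Lambda$. If $t<6$, then $\Lambda>1/36$. The ball $B(o,1)$ contains two disjoint balls of radius $1/3$, centred at $o$ and at distance $2/3$ from $o$. So (L1) gives $E_2<\lambda_2<54\le C\Lambda$. \eop

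\subsection{Proof of Theorem \ref{main}}

Flat bands, and the optimality of $\pi^2$, were treated in \ref{ex}.a. Let $\overline\Om$ be a disc.

\pp{a} Since $0\le E_1\le E_2$, Propositions \ref{lower} and \ref{upper} give
$$
c\,(E_1+D^{-2})\le\Gamma\le E_2\le C\,(E_1+D^{-2}).
$$
Corollary \ref{tubecor} (i), applied to a minimizing geodesic in $\Om$ from $o$ to $x$, gives $E_1\le V(x)+2\pi^2/d(o,x)^2$. Hence $E_1+D^{-2}\le(2\pi^2+1)\,\EE$. The reverse estimate is part of Proposition \ref{upper}. This proves (i).

\pp{b} If (ii) were false, there would be an $\eta>0$ and, after scaling, a sequence of convex discs with $D=1$, $\eps\to0$ and $\Gamma<\pi^2-\eta$. By Proposition \ref{lower}, $E_2$ would stay bounded. This contradicts Proposition \ref{limit}. \eop

\end{document}
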